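# Prescribing the centro-affine curvature of a convex hypersurface: compactness and a degree formula

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the centro-affine Minkowski problem in $\mathbb R^n$, that is, the $L_p$-Minkowski problem with the critical exponent $p=-n$. For an open and dense set of smooth positive data, with no symmetry and no closeness to a constant, we prove that the set of solutions is compact. We compute its degree in terms of solutions of the same problem on proper subspaces. A solution exists whenever this degree is not zero.

## §1. Introduction.

### 1.1. Statement of the problem.

Let $K\subset\mathbb R^n$, $n\ge2$, be a smooth, uniformly convex body with the origin in its interior, and let $h$ be its support function on $S=\mathbb S^{n-1}$. The quantity $h^{n+1}\det(\nabla^2h+hI)$ is invariant under $SL(n)$, and its inverse is the centro-affine curvature of $\partial K$. The centro-affine Minkowski problem, formulated by Chou and Wang [8], asks for which positive functions $f$ one can solve
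$$\det(\nabla^2h+hI)=f\,h^{-n-1},\qquad h>0,\quad \nabla^2h+hI>0\quad\text{on }S. \tag{E}$$
We extend $f$ and $h$ homogeneously, with degrees $0$ and $1$, and write $D$ for Euclidean derivatives. Then (E) reads $\det D^2\varphi=f$ with $\varphi=h^2/2$.

Equation (E) is the case $p=-n$ of Lutwak's $L_p$-Minkowski problem [21]. For positive data, existence is known when $p>-n$ (see [8] and the survey [3]) and when $p<-n$ (Guang-Li-Wang [11]). At the critical exponent there is an obstruction of Kazdan-Warner type.

**Theorem 1.1.** [8] *If $h$ solves (E), then $\int_S Df\otimes x\;h^{-n}=0$. For instance, there is no solution for $f=1+x_1^2$.*

Sufficient conditions are known in the plane (Ai-Chou-Wei [1], Jiang-Wang-Wei [15], Ivaki [12]). In higher dimensions they are known for rotationally symmetric data (Lu-Wang [20], Lu-Jian [19]) and for mirror symmetric data (Jian-Lu-Zhu [14]). Zhu [25] and Shan [24] treat discrete data, Li [18] constructs data with infinitely many solutions, and Jian-Lu-Wang [13] study a related prescribed curvature problem. For $n\ge3$ and general smooth $f$, we know of no compactness theorem and no degree formula. Guang, Li and Wang [11] identify the main difficulty: normalized blow-up sequences do not have a single limit model.

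We classify the limit models and compute the contribution of each one to the degree.

### 1.2. Statement of the results.

Let $V\subset\mathbb R^n$ be a subspace of dimension $k\ge1$, and $S_V=S\cap V$. Denote by $(E_V)$ equation (E) in $V$, with $k$ in place of $n$. Let $\mathcal L_h$ be the linearization at $h$ of $\det(\nabla^2h+hI)$ on $S_V$. For $k=1$ the determinant is $1$, so that $h=\sqrt f$ and $\mathcal L_h=0$.

We call $p=(V,h)$ a *critical pair* of rank $k$ if $h$ solves $(E_V)$ and
$$\int_{S_V}(\partial_\nu f)\,x\,h^{-k}=0\qquad\text{for all }\nu\in V^\perp. \tag{1.1.1}$$
The critical pairs of rank $n$ are the solutions of (E). The others will be called *critical points at infinity*. Those of rank one correspond to the critical points $\pm e$ of $\sqrt{f(x)}+\sqrt{f(-x)}$ on $S$.

Critical pairs are the critical points of $|K_h|+\frac1k\int_{S_V}fh^{-k}$ when both $V$ and $h$ vary; here $K_h\subset V$ is the body with support function $h$. For $L:V\to V^\perp$ linear and $w\in H^1(S_V)$, the second variation is
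$$\mathcal R_p(L,w)=\int_{S_V}\Big(w\mathcal L_hw+(k+1)fh^{-k-2}w^2-2h^{-k-1}w\,\partial_{Lx}f+\tfrac1k h^{-k}D^2f(Lx,Lx)\Big).$$
Let $m_+$ denote the number of positive directions of a quadratic form. Dilations and translations give $k+1$ of them, and we set $m(p)=m_+(\mathcal R_p)-k-1$.

To each critical point at infinity we attach a vector field $N_p$ on the cone of symmetric matrices $\Theta\ge0$ on $V^\perp$.

If $k\ge2$, condition (1.1.1) allows us to solve $\mathcal L_hv_\nu=h^{-k}\partial_\nu f$. We define the symmetric matrix
$$M_p(\nu,\nu')=\int_{S_V}\big(h^{2-k}\partial_\nu\partial_{\nu'}f-(k-2)\,v_\nu\mathcal L_hv_{\nu'}\big),\qquad\text{and}\quad N_p(\Theta)=\operatorname{sym}(M_p\Theta).$$

If $k=1$ and $V=\mathbb Re$, we set, for $z\in V^\perp$,
$$F_e(z)=\frac12\int_{\mathbb R}\big(f(te+z)+f(te-z)-2f(te)\big)\,dt,\qquad N_p(\Theta)=\mathbb E\operatorname{sym}\big(DF_e(z)\otimes z\big).$$
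In the expectation, $z$ is a centered Gaussian vector with covariance $\Theta$. The function $F_e$ is homogeneous of degree one.

**Definition 1.2.** A positive $f\in C^\infty(S)$ is *non-degenerate* if, at every critical point at infinity $p$,

(H1) $\mathcal R_p$ has trivial kernel;

(H2) $N_p(\Theta)\ne0$ for all $\Theta\ge0$, $\Theta\neq0$.

Under (H2), let $\iota(p)$ be the Brouwer degree of $\Theta\mapsto-N_p(\Theta)-I$ on $\{\Theta>0,\ |\Theta|<r\}$, for $r$ large. For $k\ge2$, (H2) means that $\det M_p\ne0$; then $\iota(p)=1$ if $M_p<0$, and $\iota(p)=0$ otherwise. For $k=1$, $\iota(p)=1$ if $F_e<0$, and $\iota(p)=0$ if $F_e>0$. See Lemma 2.2.

**Theorem 1.3.** *Let $n\ge2$ and let $f$ be non-degenerate. Then there are finitely many critical points at infinity, and the set of solutions of (E) is compact in $C^\infty(S)$. Set*
$$d(f)=1-\sum_{p\text{ at infinity}}(-1)^{m(p)}\,\iota(p).$$
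*If $d(f)\ne0$, then (E) has a solution. If (H1) also holds at all solutions of (E), then they are finite in number and*
$$\sum_{p\text{ solution of (E)}}(-1)^{m(p)}=d(f).$$

The hypotheses are generic, and the criterion does apply far from constants.

**Theorem 1.4.** *The non-degenerate functions form an open and dense subset of the positive functions in $C^\infty(S)$, on which $d$ is locally constant. Those for which (H1) also holds at all solutions form an open and dense subset too. In every dimension there are non-degenerate functions with $d(f)\ne0$ and $\max f/\min f$ arbitrarily large.*

For surfaces, the criterion involves only ordinary differential equations.

**Corollary 1.5.** *Let $n=3$ and let $f$ be non-degenerate. Then (E) has a solution provided*
$$\sum_{\pm e}(-1)^{m(e)}\iota(e)+\sum_{(\gamma,h)}(-1)^{m(\gamma,h)}\ne1 .$$
*The first sum runs over the critical points of $\sqrt{f(x)}+\sqrt{f(-x)}$. The second runs over the great circles $\gamma$ with $\int_\gamma\Delta_Sf<0$ and the positive solutions of $h''+h=fh^{-3}$ on $\gamma$ such that $\int_\gamma(\partial_\nu f)\,x\,h^{-2}=0$.*

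### 1.3. Comments.

For $n=2$ only rank one occurs, and the criterion is of the kind found in [1] and [15]. The new case is $n\ge3$. Theorem 1.3 is the counterpart for (E) of the theorems of Bahri-Coron [2] and Chang-Gursky-Yang [6] on scalar curvature. Like them, it gives a sufficient condition and a signed count, not a characterization of the solvable data.

Our scheme is the one used by Djadli, Malchiodi and Ould Ahmedou [9] for the Paneitz operator, following Chang-Yang [7]. One lets the non-compact group act on $f$ and solves the equation in a balanced class, where compactness holds, up to a finite dimensional multiplier. A Kazdan-Warner identity then controls the multiplier, and a degree argument makes it vanish.

Here the balanced class is that of isotropic surface area measures, and the ball of conformal parameters becomes the convex set of non-negative matrices of trace one. Two things change. Since $f$ is not close to a constant, the reduced solution need not be unique, so we keep it among the unknowns. Moreover the boundary of the parameter set has faces of every rank, and on a face of rank at least two the transformed data need not become constant.

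We also borrow Petty's curvature image construction (see [23]) and the use of second differences by Caffarelli-Li [5]. The spectral viewpoint of section 5 comes from Kolesnikov [16] and Kolesnikov-Milman [17].

Section 2 collects known facts, and section 3 contains the reduction. In section 4 we prove a Liouville theorem which identifies the limit models. Sections 5 to 7 contain the analysis near a critical pair. The main results are proved in section 8.

## §2. Preliminaries and background material.

Let $\mathcal H_j$ be the space of spherical harmonics of degree $j$, extended with homogeneity one, and $\mathcal H=\mathcal H_1\oplus\mathcal H_2$. Let $H$ be the space of functions in $H^1(S)$ orthogonal to $\mathcal H_1$. A density $\rho$ is *balanced* if $\int_S\rho q=0$ for all $q\in\mathcal H$. We write $a\otimes b=ab^T$, and $\bar h$ for the mean of $h$.

If $G$ is homogeneous of degree $0$, $\eta>0$ is homogeneous of degree $1$ and $\psi=\eta^2/2$, then
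$$\int_SG\,\eta^{-n}=c_n\int_{\mathbb R^n}G\,e^{-\psi}. \tag{2.0.1}$$
Besides the Alexandrov-Fenchel inequality, we use the following results.

**Theorem 2.1.**

(a) (Minkowski, see [23]) *If $\rho>0$ is integrable and $\int_S\rho\,y=0$, there is a unique support function $\mathcal M\rho\in H$ whose surface area measure has density $\rho$. It is positive, and $\mathcal M$ is continuous from $L^1$ to $C^0$.*

(b) (Caffarelli [4]) *If $\rho$ lies between two positive constants, then $h=\mathcal M\rho$ is $C^1$. Where $\rho$ is $C^{j,\alpha}$, $h$ is $C^{j+2,\alpha}$ and $\nabla^2h+hI>0$, with local estimates.*

(c) (Petty [22], Giannopoulos-Papadimitrakis [10]) *For each convex body $K$ there is exactly one positive definite $A\in SL(n)$ such that the surface area measure of $AK$ is balanced.*

(d) (Hilbert, see [17]) *If $h$ is smooth and $\nabla^2h+hI>0$, then $\mathcal L_h$ is self-adjoint, has exactly one positive eigenvalue, and its kernel consists of the linear functions.*

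**Lemma 2.2.** *The assertions following Definition 1.2 hold.*

**Proof.** Let $k\ge2$ and $M=M_p$. If $M\Theta+\Theta M=0$, then $\operatorname{tr}(M\Theta M)=0$, so $M\Theta=0$. This gives the meaning of (H2). If $\operatorname{sym}(M\Theta)=-I$ with $\Theta\ge0$, testing with the eigenvectors of $M$ gives $M<0$. When $M<0$ we deform $M$ to $-I$ and find degree one.

Let $k=1$. Then $\operatorname{tr}N_p=\mathbb EF_e(z)$. If $F_e>0$, the field $N_p+I$ has no zero. If $F_e<0$, we deform $N_p$ linearly to $-\Theta$ through fields of negative trace. □

## §3. A finite dimensional reduction.

Let $\bar X$ be the set of symmetric matrices $\Sigma\ge0$ of trace one, and $X$ its interior. For a matrix $A\ne0$ put $g(y)=f(Ay)$. This function is defined almost everywhere, lies between $\min f$ and $\max f$, and depends continuously on $A$ in $L^1(S)$.

**Lemma 3.1.** (i) *If $\rho>0$ is balanced, then $\mathcal M\rho$ is comparable to $\|\rho\|_1^{1/(n-1)}$, with constants depending only on $n$. In particular $\mathcal M\rho\ge c_0\overline{\mathcal M\rho}$.*

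(ii) *If $h$ is a support function with $h\ge c_0\bar h$, there is a unique $q\in\mathcal H$ such that $\eta=h-q>0$ and $\rho=g\eta^{-n-1}$ is balanced. It depends continuously on $(A,h)$, and $\eta$ is comparable to $\bar h$, uniformly in $A$.*

**Proof.** (i) The projection of the body along a unit vector $v$ has area
$$\tfrac12\int|\langle y,v\rangle|\rho\ \ge\ \tfrac12\int\langle y,v\rangle^2\rho=\tfrac1{2n}\|\rho\|_1 .$$
Take $v$ along the longest axis of the John ellipsoid. It follows that all the axes are comparable. The claim now follows from the positivity of $\mathcal M\rho$ and compactness.

(ii) We may assume $\bar h=1$. The set $\{q\in\mathcal H:q<h\}$ is convex and bounded, so the functions $h-q$ are uniformly Lipschitz. Hence $\int g(h-q)^{-n}\ge c/\min(h-q)$. This strictly convex function of $q$ is bounded at $q=0$. It therefore has a unique critical point, at which $h-q\ge c$. □

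Let $\mathcal C$ be the set of support functions $h\in H$ with $h\ge c_0\bar h$ and $\Lambda^{-1}\le\bar h\le\Lambda$. It is convex and compact, and on it the $H^1$ and $C^0$ topologies agree.

For $h\in\mathcal C$, let $T(A,h)$ be $\mathcal M\rho$, multiplied by the number closest to $1$ which brings it into $\mathcal C$. By Lemma 3.1, $\mathcal M\rho$ is comparable to $\bar h^{-(n+1)/(n-1)}$. We fix $\Lambda$ so large that every solution of $h=\mathcal M\rho$ lies in $\mathcal C$, and that no rescaling takes place near a fixed point of $T$. Set
$$W(A,h)=\int_SDf(Ay)\otimes Ay\;\eta^{-n},\qquad\mathcal G=\operatorname{sym}W .$$
The function $Df(x)\otimes x$ is homogeneous of degree $0$ and traceless. Taking $A=\Sigma^{1/2}$, we obtain a continuous map
$$\Phi(\Sigma,h)=(-\mathcal G,\ h-T)$$
on all of $\bar X\times\mathcal C$. We extend $\mathcal G$ and $T$ to $h\in H$ through the projection onto $\mathcal C$.

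**Lemma 3.2.** *At a zero of $\Phi$ we have $q\in\mathcal H_1$ and $W=0$. Hence $\eta$ is a support function, and $\psi=\eta^2/2$ solves $\det D^2\psi=g$ in the Alexandrov sense.*

**Proof.** Write $q=\langle b,y\rangle+\langle Qy,y\rangle/|y|$ with $Q$ symmetric and traceless. Since $\rho$ is balanced,
$$Y_q:=\int_SDq\otimes y\;\rho=\tfrac2n\|\rho\|_1Q-\int_S\langle Qy,y\rangle\,y\otimes y\;\rho .$$
Thus
$$Y_q\text{ is symmetric},\qquad\langle Y_q,Q\rangle\ge\tfrac1n\|\rho\|_1|Q|^2. \tag{3.2.1}$$

Let $C$ be any matrix. The body $K_h$ has surface area density $\rho$, so $\int\langle Dh,Cy\rangle\rho=|K_h|\operatorname{tr}C$ and $\int\eta\rho=\int h\rho=n|K_h|$. A change of variables then gives
$$\frac d{dt}\Big|_{0}\int_Sf(Ae^{tC}y)\,\eta^{-n}=n\int_S\langle D\eta,Cy\rangle\rho-\operatorname{tr}C\int_S\eta\rho=-n\langle Y_q,C\rangle .$$

Let $V$ be the range of $A$. The left side vanishes when $AC=0$, so the symmetric matrix $Y_q$ is supported on $V$. Since $W$ vanishes on $V^\perp$ and $\mathcal G=0$, the matrix $W$ is antisymmetric and supported on $V$. Taking $C$ supported on $V$, we get $-nY_q=AWA^{-1}$ on $V$. A symmetric matrix conjugate to an antisymmetric one is zero. So $W=Y_q=0$, and $Q=0$ by (3.2.1). □

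The field $\mathcal G$ is tangent to the boundary, in the sense that
$$\langle\mathcal Gv,v\rangle=0\qquad\text{for }v\in\ker\Sigma. \tag{3.2.2}$$
Let $\mathcal U$ be bounded and relatively open in $\bar X\times H$, with $\Phi\ne0$ on its relative boundary. By (3.2.2), for small $\tau>0$ the map $\Phi+(\tau(\Sigma-I/n),0)$ has no zero on the boundary of $\mathcal U\cap(X\times H)$. We define $\deg(\Phi,\mathcal U)$ as its Leray-Schauder degree on that set.

This degree is additive, and invariant under homotopies which preserve (3.2.2). It does not depend on how $\mathcal G$ and $T$ are extended off $\mathcal C$, as long as (3.2.2) holds and $T$ takes values in $\mathcal C$. Keeping $\tau$ fixed, we can deform $\mathcal G$ to $0$ and $T$ to a constant. Therefore
$$\deg(\Phi,\mathcal U)=1\quad\text{whenever }\mathcal U\supset\bar X\times\mathcal C. \tag{3.2.3}$$

## §4. A Liouville theorem.

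Given $V$, write $y=y'+y''\in V\oplus V^\perp$.

**Proposition 4.1.** *Let $g=g(y')$ be positive, homogeneous of degree $0$, and smooth for $y'\ne0$. Let $\psi$ be convex, homogeneous of degree $2$, positive away from $0$, with $\det D^2\psi=g$. Then $\partial_e\psi$ is linear for every $e\in V^\perp$.*

**Proof.** By Theorem 2.1(b), $\psi$ is $C^1$, and it is smooth on $\Omega=\{y'\ne0\}$. Put $Z=(2\psi-n)ge^{-\psi}$. For $u$ homogeneous of degree $s\geq0$, the divergence theorem gives
$$\int u\,(n+s-2\psi)\,e^{-\psi}=0. \tag{4.1.1}$$
In particular $\int\psi Z=n\int ge^{-\psi}$.

We claim that, for $\chi$ convex with at most quadratic growth,
$$\int_\Omega\operatorname{tr}\big((D^2\psi)^{-1}D^2\chi\big)\,ge^{-\psi}\le\int\chi Z. \tag{4.1.2}$$
Suppose first that $\chi$ is smooth and that $\psi$ is smooth away from $0$. The cofactor matrix $U$ of $D^2\psi$ is divergence free, and $UD\psi=(\det D^2\psi)\,y$. Two integrations by parts give equality. In general, we average $\psi$ over small rotations and mollify $\chi$. Then (4.1.2) follows from Fatou's lemma and the weak continuity of the Monge-Ampère measure.

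Let $P_t(y)=(D^2\psi(y))^{-1}D^2\psi(y+te)$. Since $\det P_t=1$, we have $\operatorname{tr}P_t\ge n$. Apply (4.1.2) to $\psi(\cdot\pm te)$ and add:
$$\int_\Omega(\operatorname{tr}P_t+\operatorname{tr}P_{-t}-2n)\,ge^{-\psi}\le-\int\big(\psi(y+te)-\psi(y)\big)\big(Z(y+te)-Z(y)\big).$$
Divide by $t^2$ and let $t\to0$. As $g$ is constant in the direction $e$, the right side tends to $-\int\psi_e^2(n+2-2\psi)ge^{-\psi}$, which is zero by (4.1.1).

On the left, differentiating $\log\det P_t=0$ twice shows that the integrand tends to $\operatorname{tr}\big(((D^2\psi)^{-1}D^2\psi_e)^2\big)ge^{-\psi}$. By Fatou's lemma, $D^2\psi_e=0$ in $\Omega$. So $\psi_e$ is linear on each component of $\Omega$.

If $\dim V\ge2$, there is only one component. If $\dim V=1$, the mixed derivatives agree on the two sides because $\partial\psi/\partial y'$ is continuous. □

**Proposition 4.2.** *The zeros of $\Phi$ with $\operatorname{rank}\Sigma=k$ correspond bijectively to the critical pairs of rank $k$. If such a zero corresponds to $(V,h_V)$, then $V$ is the range of $A=\Sigma^{1/2}$ and*
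$$\psi(y)=\psi_0(y')+\tfrac\beta2|y''|^2,\qquad\psi_0=\lambda\,\varphi\circ A,\quad\varphi=h_V^2/2,\quad\lambda,\beta>0. \tag{4.2.1}$$

**Proof.** Consider a zero. By Proposition 4.1, completing the square gives $\psi=\tilde\psi\circ C$, where $\tilde\psi=\psi_1(y')+|y''|^2/2$ and $C$ preserves $V^\perp$.

By uniqueness, the matrix of Theorem 2.1(c) for $\tilde\psi$ commutes with $O(V^\perp)$. It is therefore block diagonal, and scalar on $V^\perp$. Thus $\psi$ is a function of the form $\psi_2(y')+c|y''|^2$, with balanced surface area measure, composed with a map preserving $V^\perp$. By uniqueness again, this map is a multiple of an orthogonal one. This gives (4.2.1), where we choose $\lambda$ so that $\det D^2\varphi=f$ on $V$.

By (2.0.1), $W$ is a positive multiple of $\int_{S_V}Df\otimes x\,h_V^{-k}$. Its tangential part vanishes by Theorem 1.1, and the vanishing of its normal part is (1.1.1).

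Conversely, given a critical pair, Theorem 2.1(c) and the conditions $\operatorname{tr}A^2=1$ and $\det D^2\psi=g$ determine $A$, $\lambda$ and $\beta$ uniquely. Subtracting from $\sqrt{2\psi}$ its component in $\mathcal H_1$ gives a zero of $\Phi$. □

## §5. Basic estimates.

In sections 5 to 7 we fix a critical pair $p$ of rank $k$. A star marks the objects attached to the corresponding zero of $\Phi$. By (4.2.1), $\nabla^2\eta_*+\eta_*I$ is bounded and uniformly positive, although in general it is not continuous.

Let $\mathcal L=\mathcal L_{\eta_*}:H^1\to H^{-1}$, and let $\mu$ be the measure with density $g_*\eta_*^{-n}$. For $\xi$ homogeneous of degree $0$, put $|\nabla\xi|_*^2=2\psi_*\langle(D^2\psi_*)^{-1}D\xi,D\xi\rangle$. An integration by parts gives
$$\langle\mathcal L(\eta_*\xi),\eta_*\xi\rangle=\int\big((n-1)\xi^2-|\nabla\xi|_*^2\big)\,d\mu .$$
Write the eigenvalues of $\int|\nabla\xi|_*^2d\mu$ in $L^2(\mu)$ as $\ell(\ell+n-2)$, with $\ell\ge0$. Define the numbers $\ell'$ in the same way for $\psi_0$ on $V$; for $k=1$ they are $0$ and $1$.

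**Lemma 5.1.** *Counted with multiplicity, the numbers $\ell$ are the numbers $\ell'+|\alpha|$, $\alpha\in\mathbb N^{n-k}$. The form $\mathcal L$ has one positive direction and kernel $\mathcal H_1$, and*
$$\langle\mathcal Lw,w\rangle\le-c\|w\|_{H^1}^2+C\Big(\int w\rho_*\Big)^2\qquad\text{for }w\in H. \tag{5.1.1}$$

**Proof.** Consider the form $\int\langle(D^2\psi_*)^{-1}Du,Du\rangle g_*e^{-\psi_*}$ on $L^2(\mathbb R^n,g_*e^{-\psi_*})$. With the radial variable $r=\eta_*$, it equals
$$\int(u_r^2+r^{-2}|\nabla u|_*^2)\,r^{n-1}e^{-r^2/2}\,dr\,d\mu .$$
Separating variables with Laguerre polynomials, we find that its eigenvalues are $\ell+2j$, $j\in\mathbb N$.

By (4.2.1), the form is also the sum of the corresponding form on $V$ and of the Ornstein-Uhlenbeck form on $V^\perp$. So its eigenvalues are $\ell'+2j+|\alpha|$. Comparing the two lists gives the first claim.

By Theorem 2.1(d), $\ell'=0$ occurs once, $\ell'=1$ occurs $k$ times, and all other $\ell'$ exceed $1$. So $\ell=0$ occurs once, $\ell=1$ occurs $n$ times, and all other $\ell$ exceed $1$. Since $\mathcal L\eta_*=(n-1)\rho_*$, (5.1.1) follows. □

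The next lemma replaces Schauder theory, which is not available at $h_*$. All densities in it have barycenter zero and lie between two fixed positive constants.

**Lemma 5.2.** *Let $h_0=\mathcal M\rho_0$ be close to $h_*$ in $W^{2,\infty}$. Then*
$$\|\mathcal M\rho-h_0\|_{H^1}\le C\|\rho-\rho_0\|_{H^{-1}}. \tag{5.2.1}$$
*Moreover, if $h_{0,j}=\mathcal M\rho_{0,j}\to h_*$ in $W^{2,\infty}$, $t_j\to0$, and $(\rho_j-\rho_{0,j})/t_j\to r$ in $H^{-1}$, then $(\mathcal M\rho_j-h_{0,j})/t_j\to\mathcal L^{-1}r$ in $H$.*

**Proof.** Let $h_1=\mathcal M\rho$, $w=h_1-h_0$ and $\delta=\|\rho-\rho_0\|_{H^{-1}}$. Let $\mathsf V_i$ be the mixed volume of $i$ copies of $K_{h_1}$ and $n-i$ copies of $K_{h_0}$. These numbers lie between two positive constants, and
$$n(\mathsf V_n-\mathsf V_1)=\int h_1(\rho-\rho_0)=O(\delta),\qquad n(\mathsf V_{n-1}-\mathsf V_0)=\int h_0(\rho-\rho_0)=O(\delta).$$

By the Alexandrov-Fenchel inequality, $r_i=\log(\mathsf V_{i+1}/\mathsf V_i)$ is non-increasing in $i$. Both $r_1+\dots+r_{n-1}$ and $r_0+\dots+r_{n-2}$ are $O(\delta)$. Hence $r_0-r_{n-1}=O(\delta)$, and every $r_i$ is $O(\delta)$. The same inequality then gives
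$$\mathsf V_{i+2}-2\mathsf V_{i+1}+\mathsf V_i\le(\mathsf V_{i+1}-\mathsf V_i)^2/\mathsf V_i=O(\delta^2).$$
For $i=0$ the left side equals $\langle\mathcal L_{h_0}w,w\rangle/(n(n-1))$. Inequality (5.1.1) persists for $h_0$, and $\int w\rho_0=n(\mathsf V_1-\mathsf V_0)=O(\delta)$. Therefore
$$-\delta\|w\|_{H^1}\le\int w(\rho-\rho_0)=n\sum_{i=0}^{n-2}(\mathsf V_{i+2}-2\mathsf V_{i+1}+\mathsf V_i)\le-c\|w\|_{H^1}^2+C\delta^2 .$$
This proves (5.2.1).

Now let $\zeta\in H$ be smooth. The support function $h_{0,j}+t_j\zeta$ has density $\rho_{0,j}+t_j\mathcal L\zeta+o(t_j)$ in $L^\infty$. Using it as base point in (5.2.1), we get
$$\limsup\big\|(\mathcal M\rho_j-h_{0,j})/t_j-\zeta\big\|_{H^1}\le C\|r-\mathcal L\zeta\|_{H^{-1}} .$$
Let $\zeta\to\mathcal L^{-1}r$ in $H$ to conclude. □

## §6. The linearized problem.

We first choose coordinates near $p$. Let $B$ be symmetric and traceless on $V$, let $L:V\to V^\perp$, and let $\Theta\ge0$ act on $V^\perp$. Extend all three by zero. Put
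$$R=e^{L-L^T},\qquad A=R\,(e^BA_*+\Theta^{1/2}),\qquad\Sigma=AA^T/\operatorname{tr}(AA^T).$$
This is a chart of $\bar X$ near $\Sigma_*$.

Up to a scalar, $A=\Sigma^{1/2}O$ with $O$ orthogonal, continuous and close to $I$. The maps $T$ and $W$ are equivariant, so we may use $A$ in place of $\Sigma^{1/2}$ after replacing $h$ by $h\circ O$. Deforming $O$ to $I$ shows that degrees are unchanged.

We describe the traceless matrix $R^T\mathcal GR$ by three blocks: the traceless part $\mathcal G_{11}^\circ$ of its $V$-block, its off-diagonal block $\mathcal G_{21}$, and its $V^\perp$-block $\mathcal G_{22}$. In these components the differential of the chart at $p$ is block triangular. Its diagonal blocks are
$$B\mapsto\big(B\Sigma_*+\Sigma_*B-2\operatorname{tr}(B\Sigma_*)\Sigma_*\big)^\circ,\qquad L\mapsto L\Sigma_*,\qquad\Theta\mapsto\Theta .$$
They are positive, the first by the Cauchy-Schwarz inequality. So the chart preserves orientation.

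Write $h=h_*+w$, $a=(B,L)$ and $u=(a,w)$. Near $p$ we change the extension of $\mathcal G$ and $T$ off $\mathcal C$. We truncate $w$ pointwise at small levels $\pm\delta$, and define $q$ near $q_*$ by the implicit function theorem. Then $\Phi=(\Psi,-\mathcal G_{22})$, where
$$\Psi(u,\Theta)=(-\mathcal G_{11}^\circ,\ -\mathcal G_{21},\ h-T).$$

Let $\varepsilon=|\Theta|^{1/2}$ and $\vartheta=\varepsilon/(|y'|+\varepsilon)$. Put $\omega(\varepsilon)=\varepsilon$ if $k\ge2$, and $\omega(\varepsilon)=\varepsilon\log(1/\varepsilon)$ if $k=1$. Then
$$\int_S\vartheta\,|v|\le C\omega(\varepsilon)\|v\|_{H^1}. \tag{6.0.1}$$
For $k\ge2$ this is Hardy's inequality. For $k=1$ it follows from the trace inequality on the slices $y'=\text{const}$.

Given a variation $\dot g$ of $g$ and a variation $w$ of $h$, set
$$\dot\eta=w-\dot q,\qquad\dot\rho=\dot g\,\eta_*^{-n-1}-(n+1)g_*\eta_*^{-n-2}\dot\eta,\qquad\dot T=\mathcal L^{-1}\dot\rho, \tag{6.0.2}$$
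where $\dot q\in\mathcal H$ is chosen so that $\dot\rho\perp\mathcal H$. Let $\Psi'$ be the resulting formal linearization of $\Psi(\cdot,0)$ at $u=0$. It is a compact perturbation of the identity.

**Lemma 6.1.** *Let $(u_j,\Theta_j)\to0$, $t_j\to0^+$, and $u_j/t_j\rightharpoonup u$.*

(i) *If $\omega(\varepsilon_j)=o(t_j)$, then $(\Psi(u_j,\Theta_j)-u_j)/t_j\to\Psi'u-u$ strongly. In particular $\Psi'$ is the Fréchet derivative of $\Psi(\cdot,0)$ at $0$.*

(ii) *If $k\ge3$, $t_j=\varepsilon_j$ and $\Theta_j^{1/2}/\varepsilon_j\to\Gamma$, the same holds, with the variation $\Gamma y''$ of $Ay$ included in the linearization.*

**Proof.** The matrix $A$ enters only through functions $\Xi(Ay)$, with $\Xi$ smooth and homogeneous of degree $0$. At $\Theta=0$ these depend smoothly on $a$ in $L^\infty$. Introducing $\Theta$ changes them by at most $C\vartheta$.

In case (i) this change is $o(t_j)$ in $L^1$ and in $H^{-1}$ by (6.0.1), even after multiplication by a bounded function. In case (ii) the difference quotients converge in $L^2$, being dominated by $C/|y'|\in L^2(S)$.

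The truncations of $w_j$, divided by $t_j$, converge to $w$ in $L^2$. Hence $(q_j-q_*)/t_j\to\dot q$ and $(\rho_j-\rho_*)/t_j\to\dot\rho$ in $H^{-1}$, and the difference quotients of $W$ converge. Lemma 5.2 gives the convergence for $T$. □

**Proposition 6.2.** *If $p$ satisfies (H1), then $\Psi'$ is invertible and its Leray-Schauder index is $(-1)^{m(p)}$.*

**Proof.** Let $\mathcal R(a,\dot\eta)$ be the second variation at $p$ of $|K_\eta|+\frac1n\int g\eta^{-n}$, with $\Theta=0$. With $\dot\eta=\eta_*\xi$, it is
$$\mathcal R=\mathcal A_n(\xi)+\int\Big(-2\xi\,\frac{\dot g}{g_*}+\frac1n\frac{\ddot g}{g_*}\Big)d\mu,\qquad\mathcal A_n(\xi)=\int\big(2n\xi^2-|\nabla\xi|_*^2\big)d\mu .$$
Here $\dot g$ and $\ddot g$ are the derivatives in the direction $a$, and they depend only on $y'/|y'|$. Put $s=\dim\mathcal H_2$.

*Step 1: $m_+(\mathcal R)=m(p)+n+1$ and $\dim\ker\mathcal R=s$.*

Let $\Pi$ be the conditional expectation given $y'/|y'|$, with respect to $\mu$. For $\xi_0$ on $S_V$, put $J\xi_0=\xi_0\psi_0/\psi_*$. Then $\Pi J\xi_0=\frac kn\xi_0$, so $H^1(S)=JH^1(S_V)\oplus\ker\Pi$.

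The operator associated with $\mathcal A_n$ is $\xi\mapsto\operatorname{tr}\big((D^2\psi_*)^{-1}D^2(2\psi_*\xi)\big)$. The function $\psi_*J\xi_0=\psi_0\xi_0$ depends only on $y'$. Hence $\mathcal A_n(J\xi_0,\xi)=\mathcal A_k(\xi_0,\Pi\xi)$, where $\mathcal A_k$ is the analogous form on $S_V$, taken with the marginal of $\mu$. For $\xi_1\in\ker\Pi$ we obtain
$$\mathcal R(a,J\xi_0+\xi_1)=\frac kn\Big[\mathcal A_k(\xi_0)+\int\Big(-2\xi_0\frac{\dot g}{g_*}+\frac1k\frac{\ddot g}{g_*}\Big)d\mu\Big]+\mathcal A_n(\xi_1).$$

By $SL(V)$-invariance, the bracket is equivalent to $\mathcal R_p$, extended by zero to $k(k+1)/2-1$ further variables.

The positive directions of $\mathcal A_n$ correspond to $\ell<2$, and its kernel to $\ell=2$. The same is true of $\mathcal A_k$ and $\ell'$. Take $a=0$ above and use Lemma 5.1. On $\ker\Pi$, the form $\mathcal A_n$ then has $n-k$ positive directions and nullity $k(n-k)+(n-k)(n-k+1)/2$. Adding the counts proves the claim.

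*Step 2: the pairing $\langle\mathcal L\dot\eta,q\rangle$ between $\ker\mathcal R$ and $\mathcal H_2$ is non-degenerate.*

Consider the traceless matrices $C$ such that $CV^\perp\subset V^\perp$, and $C_{22}$ and $A_*C_{11}A_*^{-1}$ are symmetric. They form a space of dimension $s$, on which $C\mapsto\operatorname{sym}C$ is injective.

The pairs $(A_*e^{tC},\eta_*\circ e^{tC})$ are again critical points. So their derivative at $t=0$ lies in $\ker\mathcal R$, with $\dot\eta=\langle D\eta_*,Cy\rangle$. By the $SL(n)$-invariance of mixed volumes,
$$\langle\mathcal L\dot\eta,q\rangle=\frac d{dt}\Big|_0\int(q\circ e^{-tC})\rho_*=-\langle Y_q,C\rangle .$$
By (3.2.1) this pairing is non-degenerate. By Step 1, these directions fill $\ker\mathcal R$.

*Step 3: the index.*

Let $\mathcal Q_0(a,w,q)$ be the second variation of $|K_h|+\frac1n\int g(h-q)^{-n}$, for $w\in H$ and $q\in\mathcal H$. Let $q_2$ be the $\mathcal H_2$-part of $q$. In the variables $(a,\dot\eta,q_2)$, with $\dot\eta=w-q$,
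$$\mathcal Q_0=\mathcal R(a,\dot\eta)+2\langle\mathcal L\dot\eta,q_2\rangle+\langle\mathcal Lq_2,q_2\rangle .$$
By Steps 1 and 2, $\mathcal Q_0$ is non-degenerate and $m_+(\mathcal Q_0)=m(p)+n+1+s$.

For fixed $(a,w)$, the form $\mathcal Q_0$ is positive definite in $q$, and its minimum is attained at the $\dot q$ of (6.0.2). So $\mathcal Q=\min_q\mathcal Q_0$ is non-degenerate, with $m_+(\mathcal Q)=m(p)+1$.

The $w$-component of $\mathcal Qu$ is $\mathcal Lw-\dot\rho$. Since $W=0$ at $p$, its $a$-components are positive multiples of the linearizations of $\mathcal G_{11}^\circ$ and $\mathcal G_{21}$. Thus $\Psi'=\mathcal D^{-1}\mathcal Q$, where $\mathcal D=\operatorname{diag}(-c_1,-c_2,\mathcal L)$ with $c_1,c_2>0$, and $m_+(\mathcal D)=1$.

Choose a negative definite $\mathcal D_0$ which differs from $\mathcal D$ by an operator of finite rank. Then $\mathcal D_0^{-1}\mathcal Q$ has $m(p)+1$ negative eigenvalues, and $\mathcal D_0^{-1}\mathcal D$ has one. The index of $\Psi'$ is the product of the two signs. □

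## §7. Comparison of the maps $\mathcal G$ and $N_p$.

Let $k<n$. Put $\kappa(\varepsilon)=\varepsilon$ if $k=1$, $\kappa(\varepsilon)=\varepsilon^2\log(1/\varepsilon)$ if $k=2$, and $\kappa(\varepsilon)=\varepsilon^2$ if $k\ge3$.

**Proposition 7.1.** *Assume (H1) at $p$. There is $c>0$ such that, as $(u,\Theta)\to0$ with $\Psi(u,\Theta)=0$,*
$$\|u\|\le C\omega(\varepsilon),\qquad\mathcal G_{22}=c\,\kappa(\varepsilon)\big(N_p(\Theta/\varepsilon^2)+o(1)\big).$$
*In particular $u=0$ if $\Theta=0$.*

**Proof.** Suppose that $\omega(\varepsilon_j)=o(\|u_j\|)$ along a sequence, and apply Lemma 6.1(i) with $t_j=\|u_j\|$. A subsequence of $u_j/t_j$ converges strongly to a unit vector in $\ker\Psi'$. This contradicts Proposition 6.2, and the first estimate follows. Consequently $\|\eta-\eta_*\|_{H^1}\le C\omega$.

Put $\tilde f=f\circ R$, $x'=e^BA_*y'$ and $z=\Theta^{1/2}y''$, and let $D''$ be the gradient along $V^\perp$. Then $\mathcal G_{22}=\operatorname{sym}(I_1+I_2)$, where
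$$I_1=\int_SD''\tilde f(x'+z)\otimes z\;\eta_*^{-n},\qquad I_2=\int_SD''\tilde f(x'+z)\otimes z\;(\eta^{-n}-\eta_*^{-n}).$$
By (6.0.1), $|I_2|\le C\int\vartheta|\eta-\eta_*|\le C\omega^2$. This is $o(\kappa)$ when $k\le2$.

Since $\psi_*$ is even in $y''$, (2.0.1) gives
$$I_1=c_n\int_{\mathbb R^n}\mathcal P\,e^{-\psi_0(y')-\beta|y''|^2/2},\qquad\mathcal P=\tfrac12\big(D''\tilde f(x'+z)-D''\tilde f(x'-z)\big)\otimes z .$$
By homogeneity, $|\mathcal P|\le C\min(1,|z|^2/|x'|^2)$. For $|z|\le|x'|$ we also have
$$\mathcal P=D''^2\tilde f(x')\,z\otimes z+O(|z|^3/|x'|^3).$$

*Case $k=1$.* Since $\psi_0(y')=O(|y'|^2)$, replacing $e^{-\psi_0}$ by $1$ costs $O(\varepsilon^2)$. The integral of $\mathcal P$ in $y'$ is $DF_e(z)\otimes z+o(|z|)$, because $\tilde f\to f$ in $C^2$. The claim follows, as $N_p$ is homogeneous of degree $1/2$.

*Case $k=2$.* The region $|x'|\le|z|$ and the remainder in $\mathcal P$ contribute $O(\varepsilon^2)$. The main term is homogeneous of degree $-2$ in $x'$. Its integral in $y'$ is
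$$(\det A_*|_V)^{-1}\log(1/|z|)\,(M_p+o(1))\,z\otimes z+O(|z|^2).$$
Integrating in $y''$ gives the claim.

*Case $k\ge3$.* Along a subsequence, $\Theta^{1/2}/\varepsilon\to\Gamma$ and $u/\varepsilon$ converges weakly. By Lemma 6.1(ii), the limit solves the linearized system with source $\dot g=\partial_{\Gamma y''}f(A_*y)$. This solution is unique by Proposition 6.2, and we now write it down.

Extend $v_\nu$ with homogeneity one. Then $\operatorname{tr}((D^2\varphi)^{-1}D^2v_\nu)=f^{-1}h_V^k\mathcal L_{h_V}v_\nu=\partial_\nu f/f$. Hence, for any $C:V\to V^\perp$, the function
$$\dot\psi=\lambda\,v_{\Gamma y''}(A_*y)+\langle Cy',y''\rangle$$
satisfies $\operatorname{tr}((D^2\psi_*)^{-1}D^2\dot\psi)=\dot g/g_*$. For $\dot\eta=\dot\psi/\eta_*$ this says $\mathcal L\dot\eta=\dot\rho$. The identity holds weakly on all of $S$, because $\dot\eta\in W^{2,2}$.

The function $\dot\rho$ is orthogonal to $\mathcal H_1$ and odd in $y''$. By Step 2 of Proposition 6.2, we can choose $C$ so that it is also orthogonal to $\mathcal H_2$. The variations of $\mathcal G_{11}^\circ$ and $\mathcal G_{21}$ are integrals of functions which are odd in $y''$, so they vanish. The limit is therefore given by $a=0$ and this $\dot\eta$.

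As $1/|y'|\in L^2(S)$, we can pass to the limit in $I_1$ and $I_2$:
$$\frac{I_1+I_2}{\varepsilon^2}\to c_n\int_{\mathbb R^n}\Big(D''^2f(A_*y)\,\Gamma y''-\dot\psi\,D''f(A_*y)\Big)\otimes\Gamma y''\;e^{-\psi_*}.$$
The term containing $C$ drops out by (1.1.1). After integration in $y''$, what remains is a positive multiple of $\tilde M\Gamma^2$, where
$$\tilde M(\nu,\nu')=\int_V\big(\partial_\nu\partial_{\nu'}f-\lambda\,v_{\nu'}\partial_\nu f\big)e^{-\lambda\varphi}.$$
In polar coordinates, $\tilde M$ is a positive multiple of $M_p$. □

**Proposition 7.2.** *If $p$ satisfies (H1) and (H2), it is an isolated zero of $\Phi$ in $\bar X\times H$, of local degree $(-1)^{m(p)}\iota(p)$.*

**Proof.** For $t\in[0,1]$, consider
$$\big(\Psi(u,t^2\Theta),\ -\mathcal G_{22}(u,t^2\Theta)-(1-t)N_p(\Theta)\big).$$
The last component, tested on vectors of $\ker\Theta$, vanishes. So the homotopy preserves (3.2.2). For the same reason, the $\tau$-term in the definition of the degree may be replaced by $(0,-\tau I)$.

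Suppose that the first component vanishes at a point near $0$ with $\Theta\ne0$. By Proposition 7.1, the second is then a negative multiple of $N_p(\Theta/\varepsilon^2)+o(1)$, uniformly in $t$. It is not zero, by (H2). If $\Theta=0$, then $u=0$. So $0$ is the only zero in a neighbourhood independent of $t$.

At $t=0$ the map is a product. Its degree is given by Proposition 6.2 and the homogeneity of $N_p$. □

**Remark 7.3.** Under (H1), the implicit function theorem on $S_V$ continues $p$ to a critical pair $p(f')$ of each $f'$ close to $f$ in $C^\infty$. Let $f_j\to f$. After rotations which keep $V$ fixed, (4.2.1) shows that the base points attached to $p(f_j)$ converge to $h_*$ in $W^{2,\infty}$. Lemma 5.2 allows such base points. So the proofs of Lemma 6.1 and Proposition 7.1 apply to $f_j$, in coordinates centered at $p(f_j)$.

Hence, in a fixed neighbourhood of $p$, the pair $p(f')$ is the only zero with $\Theta=0$. If (H2) holds at $p$, it is the only zero there.

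## §8. Proof of Theorems 1.3 and 1.4 and of Corollary 1.5.

**Proof of Theorem 1.3.** The zero set of $\Phi$ is compact. By Propositions 4.2 and 7.2, the zeros with $\Sigma\in\partial X$ are isolated in it. So they are finite in number, and the other zeros form a compact subset of $X\times\mathcal C$.

These other zeros correspond to the solutions $(\det A)^{1/n}\eta\circ A^{-1}$ of (E). The solutions therefore lie between two positive constants, and Theorem 2.1(b) gives compactness in $C^\infty$.

By (3.2.3) and Proposition 7.2, the degree of $\Phi$ around the interior zeros is $d(f)$. This gives existence when $d(f)\neq0$. The last assertion follows from Lemma 6.1 and Proposition 6.2 with $k=n$. □

**Proof of Theorem 1.4.** *Openness.* Let $f$ be non-degenerate and $f'$ close to $f$. By compactness and Remark 7.3, the only zeros of $\Phi_{f'}$ near $\partial X\times\mathcal C$ are the pairs $p(f')$. They satisfy (H1) and (H2), with the same $m$ and $\iota$. So $f'$ is non-degenerate, $d(f')=d(f)$, and the bounds on the solutions are uniform in $f'$. It follows that (H1) at all solutions is an open condition too.

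*Density.* Fix $k\le n$ and $j$, and consider the critical pairs of rank $k$ with $j^{-1}\le h\le j$. They form a compact set, by Theorem 2.1(b). The functions $f$ for which one of them violates (H1), or (H2) when $k<n$, form a closed set. By Baire's theorem, it suffices to show that this set has empty interior. We use three kinds of variations of $f$ at a critical pair.

1. The values of $f$ and of its normal derivatives on $S_V$ can be varied freely. So variations of $f$ span the cokernel of the Fredholm system $(E_V)$, (1.1.1). This system has index zero, and its linearization is given by $\mathcal R_p$.
2. If $2\le k<n$, adding $\langle Cx'',x''\rangle/|x|^2$ to $f$ keeps $p$ critical and changes $M_p$ by a positive multiple of $C$.
3. If $k=1$, adding $1-\langle x,e\rangle^2/|x|^2$ to $f$ keeps $p$ critical and changes $F_e(z)$ by $\pi|z|>0$.

By compactness, finitely many such variations suffice. They span a finite dimensional family of functions, whose critical pairs near our compact set form a smooth manifold of the same dimension. By Sard's theorem, (H1) holds for almost every member of the family.

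For $2\le k<n$, $M_p$ is a submersion on this manifold. So $\{\det M_p=0\}$ projects to a null set of parameters.

For $k=1$, the function $\Theta\mapsto\mathbb EF_e(z)$ is smooth on each manifold of matrices of fixed positive rank. By 3 and Sard's theorem, $0$ is a regular value of it for almost every parameter. For symmetric $C$,
$$\langle N_p(\Theta),C\rangle=\frac d{dt}\Big|_0\mathbb EF_e(e^{tC}z),$$
and the curves $e^{tC}\Theta e^{tC}$ span the tangent space of that manifold. Also $\operatorname{tr}N_p=\mathbb EF_e(z)$. A zero of $N_p$ would thus be a critical point at level $0$. Hence (H2) holds for almost every parameter.

*Functions with $d(f)\ne0$.* We argue by induction on $n$. Let $V=e_n^\perp$ and $k=n-1$. For a critical pair $p$ on $V$, let $\sigma$ be the number $M_p$ if $n\ge3$, and $F_{e_1}(e_2)$ if $n=2$. We first construct $f_*$ with exactly one critical pair $p$ on $V$, satisfying (H1) and $\sigma=0$.

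If $n=2$, take $e_1$ to be a non-degenerate critical point of $\sqrt{f_*(x)}+\sqrt{f_*(-x)}$. A bump of height $\delta$ and width $r$, at distance $r$ from $e_1$, changes $\sigma$ by an amount of order $\delta/r$. So we can arrange $\sigma=0$.

If $n\ge3$, use the induction hypothesis to choose $f_*|_V$ non-degenerate, with solutions $h_1,\dots,h_r$, $r\ge1$, all satisfying (H1) in $V$. For $i\ne1$, the functions $x_ah_i^{-k}$ do not all lie in the span of the $x_bh_1^{-k}$; otherwise $h_i/h_1$ would be constant. So we can choose $\partial_nf_*$ on $S_V$ such that (1.1.1) holds for $h_1$ only.

Next, $h_1^2$ is not a quadratic form, since constant data are degenerate. Hence $h_1^{2-k}$ is linearly independent of the functions $x_ax_bh_1^{-k}$. We can therefore choose $\partial_n^2f_*$ on $S_V$ so that $\sigma=0$, while the last term of $\mathcal R_p$ is a large positive definite form in $L$. Then (H1) holds at $p$.

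In both cases $f_*$ is arbitrary away from $V$, so its oscillation can be as large as we wish.

For $f$ near $f_*$, let $\sigma(f)$ be the value of $\sigma$ at $p(f)$. Every other critical point at infinity of $f$ lives on a subspace $V'$ different from that of $p(f)$. For $n\geq3$ this follows from the uniform bounds in dimension $n-1$ and from (H1) at $p$.

Given such a $V'$, there are variations $\zeta$ of $f$ which keep $p(f)$ critical and satisfy $d\sigma(\zeta)=1$. They can be taken to vanish on a fixed neighbourhood of $S_{V'}$ and to have arbitrarily small supremum norm. For $n=2$, use the thin bumps above. For $n\ge3$, use the square of the normal coordinate times a thin cut-off.

Thus $\{\sigma=0\}$ is a smooth hypersurface. Adding multiples of $\zeta$ makes the variations 1 to 3 at $V'$ tangent to it. This does not change their jets along $V'$, nor the positivity in 3. The density argument therefore applies within the hypersurface. It gives $f$ with $\sigma(f)=0$ such that all critical points at infinity other than $p(f)$ satisfy (H1) and (H2).

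Since $k=n-1$, every point of $\partial X$ near $p$ has $\Theta=0$. By Remark 7.3, $f$ has finitely many critical points at infinity, and those of $f\pm t\zeta$, for small $t>0$, are their continuations. Both functions are non-degenerate. Their contributions to $d$ agree except at $p$, where $\iota$ is $0$ for one and $1$ for the other. So one of them has $d\ne0$. □

**Proof of Corollary 1.5.** For $n=3$ and $k=2$, equation $(E_V)$ is $h''+h=fh^{-3}$ on $\gamma=S_V$, and $M_p=\int_\gamma\partial_\nu^2f=\int_\gamma\Delta_Sf$. Apply Theorem 1.3 and Lemma 2.2. □
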